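\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\psl}{\mathrm{PSL}(2,\R)}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\area}{area}
\theoremstyle{plain}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Geometrising representations of positive volume in $\mathrm{PSL}(2,\mathbb R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Deroin--Tholozan conjecture in full. A representation of a closed surface group into $\psl$ with positive volume is the holonomy of a branched hyperbolic structure, unless it is non-faithful, has discrete image, and has the same volume as the quotient by its image. In particular, Goldman's conjecture on dense representations holds in every genus and every non-zero Euler class. We also show that a representation of positive volume sending a simple closed curve to an irrational rotation is realised in every stratum allowed by its volume.
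\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$. A \emph{branched hyperbolic structure} on $S$ is a hyperbolic metric with finitely many singular points, each of angle $2\pi(k+1)$ for an integer $k\geq1$, called its order. Such a structure has an orientation-preserving developing map and a holonomy $\rho\colon\pi_1(S)\to\psl$. The representations obtained in this way are called \emph{geometrisable}. The volume $\vol(\rho)=-2\pi e(\rho)$ of a geometrisable representation is the area of the metric, so it is positive. Our main result determines exactly when the converse fails.

\begin{thma}\label{A}
Let $\rho\colon\pi_1(S)\to\psl$ have positive volume and image $G$. Then $\rho$ fails to be geometrisable if and only if $\rho$ is non-faithful, $G$ is discrete and
\[
\vol(\rho)=\vol(G\backslash\HH).
\]
In particular, every representation with positive volume and dense image is geometrisable.
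\end{thma}

One step of the proof gives more precise information. The \emph{stratum} associated with a partition of $b$ consists of the structures whose orders form that partition.

\begin{thma}\label{B}
Let $\rho$ have volume $2\pi(2g-2-b)>0$ and send some simple closed curve to an elliptic element of infinite order. Then the closure of the $\Mod(S)$-orbit of $[\rho]$ contains every character of the same volume that sends a simple closed curve to an elliptic element. Moreover, $\rho$ is realised in the stratum of every partition of $b$.
\end{thma}

For the remaining representations we prove existence only, and we do not determine the strata in which they are realised.

\subsection{The conjecture and earlier work}
Representations of maximal volume are Fuchsian by Goldman's theorem \cite{Go88}. Tan \cite{Tan} found discrete representations of positive volume that are not geometrisable, and Goldman conjectured that dense ones always are \cite[Conjecture 3.9]{Go06}. Theorem~\ref{A} is the strong form of this conjecture stated by Deroin and Tholozan \cite[Conjecture 1]{DT}.

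After partial results of Mathews \cite{Ma}, three cases have been settled.
\begin{itemize}
\item Deroin and Tholozan \cite{DT} treated the volume $2\pi(2g-3)$.
\item Faraco treated discrete representations, first without torsion \cite{Fa21} and then in general \cite{Fa26}.
\item Lin \cite{Lin} treated representations sending every simple closed curve to a hyperbolic element. Using the ergodicity theorem of March\'e and Wolff \cite{MW}, he deduced the conjecture for almost every representation.
\end{itemize}
What remained were the dense representations with a non-hyperbolic simple closed curve and volume below $2\pi(2g-3)$, for which only this almost-everywhere statement was available. Our proof does not use these three results, but it owes important ideas to them, as we now explain.

\subsection{Idea of the proof}
If some simple closed curve is an irrational rotation, Dehn twists approximate a Hamiltonian flow. Goldman--Xia \cite{GX} and March\'e--Wolff \cite{MW} use this to prove ergodicity. We show that it forces each individual orbit closure to have interior, and Theorem~\ref{B} follows.

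Otherwise the elliptic simple closed curves have bounded order. We minimise the area of equivariant maps by letting harmonic maps degenerate, as in \cite{DT,Lin}. The least area turns out to be quantised, even when prescribed curves are required to shrink to points. We can therefore shrink a maximal family of trivial curves, elliptic curves and boundaries of reducible handles at no cost. On the remaining pieces, almost minimising maps have no short curve of these kinds.

On these pieces we follow Lin's strategy: start with a map that folds along short curves, advance the folds by moving branch points, and merge folds that meet. Our merging procedure cuts the surface along geodesic loops and reassembles it, and it works in the presence of cone points and cusps. Parabolic folds can advance forever, and we exclude them by a trace computation. Finally we smooth the shrunken curves by slit constructions of the kind used in \cite{Tan,Fa21}. This last step fails only for the exceptions in Theorem~\ref{A}.

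\subsection{Structure of the paper}
\S\ref{s:back} fixes conventions and describes the slit constructions. \S\ref{s:irr} proves Theorem~\ref{B}. \S\ref{s:rat} studies least area when all elliptic curves have finite order, and \S\ref{s:folds} removes the folds. \S\ref{s:end} completes the proof of Theorem~\ref{A}.

\section{Hyperbolic structures}\label{s:back}

\subsection{Conventions}
Curves are simple, closed and essential. A curve is \emph{hyperbolic}, \emph{parabolic}, \emph{elliptic} or \emph{trivial} according to its holonomy, trivial meaning the identity. Two curves are \emph{dual} if they meet exactly once. A \emph{handle} is a one-holed torus.

A representation is \emph{reducible} if it fixes a point of $\partial\HH$. It is \emph{elementary} if it is reducible, fixes a point of $\HH$ or preserves a geodesic. Elementary representations of closed surface groups have volume zero. Traces and matrix entries are those of lifts to $\mathrm{SL}(2,\R)$, and we often write $\gamma$ for $\rho(\gamma)$. A non-elliptic isometry moving a point $x$ by a small distance $s$ is $O(s)$-close to the identity, as seen from $x$.

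A \emph{map} on a surface is a piecewise smooth equivariant map $u$ from its universal cover to $\HH$. Lengths and distances on the surface are measured through $u$. If $\omega$ is the area form, the \emph{area} of $u$ is $\int|u^*\omega|$ and its \emph{signed area} is $\int u^*\omega$. On a closed surface the signed area is the volume.

\begin{lem}\label{l:join}
The geodesic homotopy between two equivariant maps of a closed curve has area at most the sum of their lengths.
\end{lem}

\begin{proof}
Along a segment of length $L$, a normal Jacobi field with end norms $s,t$ has integral at most $(s+t)\tanh(L/2)$.
\end{proof}

Thus maps on the components of a cut surface can be joined at a cost bounded by their boundary lengths. By Stokes' theorem, the signed area of a map on a compact surface is determined by the holonomy, up to an error bounded by the boundary length.

A \emph{positive} or \emph{negative structure} is a map which develops a hyperbolic cone metric and respectively preserves or reverses orientation. Its \emph{singular points} are branch points and \emph{cone points}. We reserve the second name for elliptic boundary curves collapsed to points.

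A geodesic triangulation having the singular points among its vertices stays non-degenerate when the holonomy is perturbed. Hence the holonomies of each stratum form an open $\Mod(S)$-invariant set. This is the Ehresmann--Thurston principle. \emph{To realise $\rho$, it therefore suffices to realise a point of its orbit closure.}

\subsection{Slit constructions}

\begin{lem}\label{l:fuse}
Suppose that a map is constant, equal to $o$, on a connected subsurface $Q$. Suppose that beyond the boundary curves of $Q$ it develops cones with apex $o$ and angles $\theta_1,\dots,\theta_m>0$, where $m\ge2$.
\begin{enumerate}
\item If $Q$ is planar and all the cones are positive, the map can be changed near $Q$ into a positive structure with a branch point.
\item If two of the cones have opposite signs, the area can be strictly decreased.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q'$ be the union of $Q$ with the discs of small radius $s$ about the apices. Fix $y$ at distance $s$ from $o$.

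(1) Join the boundary circles of $Q'$ by a star with one leg for each circle. Slide the feet along the circles until, for one lift of the star, they all develop to $y$. Redefine the map to be $y$ on the star. The complement of the star is a disc whose boundary turns monotonically about $o$ through the angle $\sum\theta_j$, which is therefore a multiple of $2\pi$. Fill this disc radially and collapse the star. The centre has angle $\sum\theta_j$, and the collapsed star has angle $2\pi m$.

(2) Join the two circles, of angles $\theta_+$ and $\theta_-$, by an arc mapped to $y$ in the same way. The resulting closed path is homotopic, within the circle of radius $s$, to a monotone path of angle $\theta_+-\theta_-$. Cone this path to $o$. The area $(\theta_++\theta_-)(\cosh s-1)$ has been replaced by $|\theta_+-\theta_-|(\cosh s-1)$.
\end{proof}

\begin{lem}\label{l:sum}
Let $S'$ be a closed surface with a positive structure and holonomy group $G'$. Then $G'$ acts cocompactly on $\HH$. Let $\rho$ be a representation of a connected sum $S'\#S''$ which kills the separating curve and restricts to the given holonomy on $S'$.
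\begin{enumerate}
\item If $S''$ carries a positive structure, so does $S'\#S''$, with a branch point. If $S''$ carries a negative structure, some map on $S'\#S''$ has area less than the sum of the two areas.
\item Let $S''$ be a torus whose generators are sent to $1$ and $\beta$. If $S'$ has a branch point or $\beta\notin G'$, then $S'\#S''$ carries a positive structure with a branch point.
\end{enumerate}
\end{lem}

\begin{proof}
Geodesics lift through the developing map of a closed structure, so this map is onto. This gives cocompactness.

In both cases the surface is obtained by attaching a tube with trivial core, and the feet of the tube can be moved along arbitrary paths. By Lemma~\ref{l:fuse}, it suffices to find two distinct points with lifts whose developed images agree, in (1), or differ by $\beta$, in (2). In (1) this follows from surjectivity.

In (2), if $\beta\notin G'$, take $x$ with $\beta x\notin G'x$ and preimages of $x$ and $\beta x$. If there is a branch point, take two distinct points next to it that develop to the same point $y$. One of them is distinct in $S'$ from a given preimage of $\beta^{-1}y$.
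\end{proof}

\section{Irrational elliptic curves}\label{s:irr}

In this section $\rho$ is as in Theorem~\ref{B}, so $0<|e(\rho)|<2g-2$. The component $\mathfrak X$ of the character variety containing $[\rho]$ is an analytic symplectic manifold. Let $Z\subset\mathfrak X$ be the orbit closure of $[\rho]$.

\begin{thm}[{March\'e--Wolff \cite[Theorem 1.6]{MW}}]\label{t:MW}
If $0<|e|<2g-2$, then $\Mod(S)$ acts ergodically on the set of characters of Euler number $e$ that have a non-hyperbolic curve.
\end{thm}

Let $H_\gamma$ be the Hamiltonian vector field of the trace of a curve $\gamma$. It is analytic and defined up to sign. Where $\gamma$ is elliptic, its orbits are the circles obtained by regluing along $\gamma$ with a rotation \cite{Go86}. The Dehn twist $T_\gamma$ turns such a circle by the angle of $\gamma$. So if a point of $Z$ sends $\gamma$ to an elliptic element of infinite order, the whole circle through it lies in $Z$.

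\begin{lem}\label{l:nonsep}
Some point of $Z$ sends a non-separating curve to an elliptic element of infinite order.
\end{lem}

\begin{proof}
Suppose not. Let $c$ be a separating curve with $\rho(c)$ elliptic of infinite order, and let $S_1,S_2$ be its sides, with base point on $c$. Use the disc model with $\rho(c)$ fixing $0$, and let $(p_\gamma,q_\gamma)$ be the first row of a lift of $\rho(\gamma)$ to $\mathrm{SU}(1,1)$.

Let $A_1$ be the set of non-separating simple loops $\alpha$ in $S_1$ with $c=\alpha'\alpha$, where $c,\alpha,\alpha'$ bound an embedded pair of pants. Define $A_2$ in $S_2$ likewise by $c^{-1}=\beta\beta'$. Then $\alpha\beta$ is simple and non-separating. Along the twist circle of $c$, half its trace is $\operatorname{Re}(p_\alpha p_\beta)+|q_\alpha q_\beta|\cos(t+t_0)$. Our assumption gives
\begin{equation}\label{e:pq}
|\operatorname{Re}(p_\alpha p_\beta)|\ge1+|q_\alpha q_\beta|\qquad\text{whenever }q_\alpha q_\beta\ne0 .
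\end{equation}

Each $S_i$ contains a non-separating curve that is hyperbolic or parabolic. Otherwise all its non-separating curves have finite order, and by Selberg's lemma they have finitely many traces. As $c$ is non-trivial, $S_i$ contains a non-abelian handle. Choose $\gamma$ non-separating in this handle with $|\tr\gamma|=2\cos(\theta/2)$ maximal, $0<\theta\le\pi$, and let $\gamma'$ be dual to it in the handle. Then $\tr(\gamma^k\gamma')=\pm2R\cos(\varphi+k\theta/2)$ with $R>1$. For some $k$ this exceeds $2\cos(\theta/4)$ in absolute value, a contradiction. Twisting along the curve just found shows that $\rho(A_i)$ is unbounded.

Suppose $g=2$, so that $e(\rho)$ is odd. Let $\operatorname{diag}(e^{i\varphi_j},e^{-i\varphi_j})$ be the commutator lift of the boundary of $S_j$. Then $\varphi_1+\varphi_2\equiv\pi\pmod{2\pi}$. In a handle, $\alpha'$ is conjugate to $\alpha^{-1}$, so $\operatorname{Re}(e^{i\varphi_1}\bar p_\alpha)=\operatorname{Re}p_\alpha$. Hence $2\arg p_\alpha\equiv\varphi_1$, and likewise $2\arg p_\beta\equiv\varphi_2$. Thus $\operatorname{Re}(p_\alpha p_\beta)=0$, contradicting \eqref{e:pq}.

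So we may assume that $S_1$ has genus at least two. By \eqref{e:pq}, $\arg p_\alpha$ has a single limit modulo $\pi$ as $\rho(\alpha)\to\infty$ with $\alpha\in A_1$. Since $\alpha(0)/\alpha^{-1}(0)=-p_\alpha/\bar p_\alpha$, the boundary limits of $\alpha(0)$ and $\alpha^{-1}(0)$ differ by a fixed rotation.

Let $\delta\subset S_1$ be non-separating and hyperbolic or parabolic, with fixed points $\delta^\pm$. Let $u$ and $v$ be disjoint arcs from $c$ to the two sides of $\delta$. Apply the previous paragraph to the loops $u\delta^kv^{-1}$, or to their inverses. It shows that $\xi(u)=u\delta^+$ is the image of $v\delta^-$ under a fixed rotation. The same relation holds for $(\phi u,\phi v)$, for every mapping class $\phi$ of $S_1$ cut along $\delta$. Hence $\xi(\phi Tu)=\xi(\phi u)$ whenever $T$ fixes $u$ or $v$.

In the cut surface choose a three-holed torus bounded by $c$, one side of $\delta$ and a third curve $d$. The star relation \cite{Ge} writes $T_cT_\delta T_d$ as a word in the twists along three disjoint curves separating the holes and one curve dual to all three. We can choose $u$ and $v$ so that each of these four curves misses $u$ or misses $v$. Therefore $\xi(u)=\xi(T_cT_\delta T_du)=c^{\pm1}\xi(u)$. This is impossible, as $c$ is elliptic.
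\end{proof}

\begin{lem}\label{l:open}
The set $Z$ contains a non-empty open set on which some curve is elliptic.
\end{lem}

\begin{proof}
Call $(M,\gamma)$ \emph{good} if $M\subset Z$ is a connected analytic submanifold, $\gamma$ is non-separating and elliptic on $M$, and $\gamma$ has infinite order on a dense subset of $M$. Good pairs exist by Lemma~\ref{l:nonsep}. Consider those of maximal dimension. For such a pair $H_\gamma$ is tangent to $M$, since otherwise its flow would sweep out a larger one.

Let $\gamma'$ be dual to $\gamma$. Along a twist circle of $\gamma$, its trace is $2R\cos(t/2+\varphi)$ with $R\ge1$. So it is elliptic and non-constant on an open piece $M'$ of some translate of $M$ by the flow. Then $(M',\gamma')$ is good, and $H_{\gamma'}$ is tangent to $M'$.

Translates of $M$ by nearby times share open subsets. Hence an analytic vector field is tangent to $M'$ if and only if it is tangent to $M$. Any two non-separating curves are joined by a chain of dual curves. By induction, $H_\delta$ is tangent to $M$ for every non-separating $\delta$.

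It remains to see that the differentials of these traces span the cotangent space at a point of $M$. The representation is non-elementary, so some $\gamma'$ dual to $\gamma$ does not commute with it. Then $1,\gamma,\gamma',\gamma\gamma'^{\pm1}$ span the $2\times2$ matrices, where the sign is chosen to give a simple loop based on the boundary of the handle.

Consider a first-order deformation fixing all non-separating traces. After conjugation it is zero on this handle. Let $x$ be a standard generator of the complement, and let $y$ be one of $\gamma,\gamma',\gamma\gamma'^{\pm1}$. One of $yx$, $yx^{-1}$ is simple and non-separating, and $\tr yx+\tr yx^{-1}=\tr y\tr x$. So $\tr(y\dot x)=0$, and also $\tr\dot x=0$. Hence $\dot x=0$, and $M$ is open.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Lemma~\ref{l:open} and Theorem~\ref{t:MW}, $Z$ has full measure in the open set of characters with an elliptic curve. Being closed, it contains that set. It remains to find, in each stratum, one structure with an elliptic curve.

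Fix $\theta\in(0,2\pi)$. As $b<2g-2$, there is a hyperbolic surface of genus $g-1$ with two cone points of angles $\theta$ and $2\pi b-\theta$ \cite{Tr}. Join them by a tube and apply Lemma~\ref{l:fuse}(1). The core of the tube is elliptic. The centre has order $b-1$ and is joined to a simple branch point by two radii making the angle $\theta$.

Slit along the $b$ radii at angles in $2\pi\Z$ from one of these two, and glue each side of a slit to the facing side of the next slit. This merges the two points into one of order $b$. That point can be split locally according to any partition of $b$; see \cite{CDF}.
\end{proof}

\section{Rational representations}\label{s:rat}

Call a representation \emph{rational} if all its elliptic curves have finite order. By Selberg's lemma, these orders then divide some integer $N$. The same $N$ works for every point of the orbit closure. In particular, \emph{the traces of curves take only finitely many values in $(-2,2)$}. In this section and the next, $\rho$ is a rational non-elementary representation of a closed surface $S$, of arbitrary volume.

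\subsection{Two trace estimates}
The first is a form of Goldman's trace reduction \cite{Go03}.

\begin{lem}\label{l:handle}
There is $\varepsilon>0$ such that no dual curves $\alpha,\beta$ have $\tr[\alpha,\beta]>2$ and $\tr\alpha,\tr\beta,\tr\alpha\beta\in(2-\varepsilon,2+\varepsilon)$.
\end{lem}

\begin{proof}
Write $x,y,z$ for the three traces, and put $\kappa=\tr[\alpha,\beta]=x^2+y^2+z^2-xyz-2$. For small $\varepsilon$, no curve has trace in $(2-\varepsilon,2)$.

If $2<x\le y\le z$, then $z$ is the larger root of this quadratic equation, and
\[
(2z-xy)^2=(x^2-4)(y^2-4)+4(\kappa-2).
\]
A change of generators replaces $z$ by $xy-z>2-\varepsilon$, which is smaller by at least $2\sqrt{\kappa-2}$. After finitely many steps we may assume that $\alpha$ is parabolic.

The traces of the curves $\alpha^k\beta$ then form an arithmetic progression of step $\sqrt{\kappa-2}$. This step tends to $0$ with $\varepsilon$, so there are too many traces in $(-2,2)$.
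\end{proof}

Let $c$ be a parabolic curve, normalised to act by $z\mapsto z\pm1$. A loop $\beta$ based on $c$ is \emph{adjacent} to $c$ if $c$ and $\beta$ are two boundary curves of an embedded pair of pants.

\begin{lem}\label{l:para}
There are no sequences $\alpha,\beta$ adjacent to $c$ on opposite sides, with disjoint pairs of pants, such that either
\begin{enumerate}
\item $\alpha_{21}=0$ and $0<(\tr^2\alpha-4)\beta_{21}^2\to0$; or
\item the traces are bounded, and $\alpha_{21},\beta_{21}$ are non-zero and tend to $0$.
\end{enumerate}
\end{lem}

\begin{proof}
Orient the loops so that $\alpha\beta$ is simple. Let $u_t$ be the translation by $t$, and put $f(t)=\tr(\alpha u_t\beta u_{-t})$. The values of $f$ at the integers are traces of curves. The function $f$ is a polynomial of degree at most two, with $f''=-2\alpha_{21}\beta_{21}$ and
\[
f'^2=2\alpha_{21}\beta_{21}(\tr\alpha\tr\beta-2f)+(\tr^2\alpha-4)\beta_{21}^2+(\tr^2\beta-4)\alpha_{21}^2 .
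\]
In case (1), $f$ is affine with small non-zero slope, a contradiction.

In case (2), the third boundary curve of the pants of $\beta$ gives a loop $\beta'$ with $\alpha\beta'$ simple, $\beta'_{21}=-\beta_{21}$ and $\tr\beta'=\tr\beta\pm\beta_{21}$. Elliptic traces are isolated among traces of curves, so neither $\beta$ nor $\beta'$ is elliptic. The same applies to $\alpha$.

Choosing lifts, and replacing $\beta$ by $\beta'$ if necessary, we get $\tr\alpha,\tr\beta\ge2$ and $\alpha_{21}\beta_{21}>0$. Then $f$ crosses the whole interval $(-2,2)$ with small derivative, again a contradiction.
\end{proof}

\subsection{Least area}
Let $\Sigma$ be a compact surface with a representation that has no hyperbolic boundary curve. Let $a(\Sigma)$ be the limit, as $\varepsilon\to0$, of the infimum of the areas of maps with boundary length at most $\varepsilon$.

For a multicurve $\cC\subset S$ without hyperbolic components, let $a(\cC)$ be the sum of $a(\Sigma)$ over the complementary components. Write $a(\rho)=a(\emptyset)$. By Lemma~\ref{l:join}, $a(\cC)$ increases with $\cC$. The function $a(\rho)$ is $\Mod(S)$-invariant and upper semicontinuous, and $a(\rho)\geq|\vol(\rho)|$.

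The next statement is a relative version of the degeneration used in \cite{DT,Lin}, which goes back to \cite{SY}.

\begin{prop}\label{p:deg}
There are multicurves $\cC_n\supset\cC$, all of one topological type, and maps $u_n$ with the following properties.

The lengths of $\cC_n$ tend to $0$ and the areas tend to $a(\cC)$. Identify the components of $S\setminus\cC_n$ with fixed surfaces $Y$, and normalise suitably by an isometry on each. Then the holonomies converge on each $Y$, and $u_n$ converges smoothly on compact sets to a map $u_Y$.

Each $u_Y$ is either constant or a positive or negative structure, whose punctures are cusps, cone points, or points with trivial holonomy. Finally,
\[
a(\cC)=\sum_Y\area(u_Y)\in\tfrac{2\pi}{N}\Z .
\]
\end{prop}

\begin{proof}
Take a map for which $\cC$ has length at most $\varepsilon$. Add to its pull-back metric a small multiple of a smooth metric, and insert along each curve of $\cC$ a cylinder of height $\sqrt\varepsilon$ on which the map does not depend on the height. The map is $1$-Lipschitz, so its energy is at most the area of this metric. Conversely, energy bounds area, and a cylinder of large modulus and bounded energy contains a circle of small length. So $a(\cC)$ is the least limit of energies along sequences of conformal structures that pinch $\cC$.

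Choose a sequence attaining this limit, with harmonic maps \cite{Co}. Pass to a limit in the Deligne--Mumford compactification, and let $\cC_n$ be the pinched curves. The interior gradient estimate gives convergence of the normalised maps, and hence of the holonomies, on each $Y$.

The Hopf differential of $u_Y$ vanishes. Otherwise a compactly supported change of conformal structure would lower the energies by a fixed amount while still pinching $\cC$. So $u_Y$ is constant, holomorphic or antiholomorphic.

Finite energy gives circles of arbitrarily small length round each puncture. Cut along these and reconnect by Lemma~\ref{l:join}. A diagonal argument gives the maps $u_n$ and shows $a(\cC)\le\sum\area(u_Y)$. The reverse inequality is lower semicontinuity of the energy.

The holonomy at a puncture is not hyperbolic. Suppose $u_Y$ is holomorphic and non-constant. If this holonomy fixes a point, then in the disc model $u_Y=z^\kappa h(z)$ with $0\le\kappa<1$, and $h$ has a removable singularity. If it is a unit translation, $\exp(2\pi iu_Y)$ is a holomorphic map of degree one between punctured discs, and we have a cusp. All the angles lie in $\frac{2\pi}N\Z$, and by Gauss--Bonnet so do the areas.
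\end{proof}

\subsection{Free multicurves}\label{ss:free}
Call $\cC$ \emph{free} if $a(\cC)=a(\rho)$. \emph{Until the end of \S\ref{s:folds}, assume that no trivial curve is free.}

Fix a maximal free multicurve $\cC$ each of whose curves is elliptic, or is parabolic and bounds a reducible handle. Call its complementary components \emph{pieces}.

\begin{lem}\label{l:elem}
An elementary piece is a reducible handle, or has finite cyclic holonomy, or is a four-holed sphere whose boundary holonomies are half-turns about points of a geodesic and whose translation group is dense.
\end{lem}

\begin{proof}
A reducible piece has no elliptic boundary curve. If it were not one of the handles, all its boundary curves would bound reducible handles sharing its fixed point, and $\rho$ would be reducible. A piece fixing a point of $\HH$ is generated by rotations of finite order.

Any other elementary piece preserves a geodesic, and its boundary holonomies are half-turns. Mapping it into this geodesic shows that any non-hyperbolic curve in it can be added freely to $\cC$. So all its non-peripheral curves are hyperbolic.

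A handle in it would have an elliptic generator or a trivial boundary, so the piece is planar. It has an even number of holes, and a curve round three holes is elliptic, hence peripheral. So there are four holes. If the translation group were cyclic, Euclid's algorithm would produce a trivial curve.
\end{proof}

\begin{lem}\label{l:tame}
Let $\Sigma$ be a non-elementary piece. There is $\delta>0$ such that the following hold for every map on $\Sigma$ with boundary length at most $\delta$ and area at most $a(\Sigma)+\delta$.
\begin{enumerate}
\item A non-peripheral curve of length at most $\delta$ is hyperbolic or parabolic, and does not bound a reducible handle.
\item No two dual curves both have length at most $\delta$.
\item $\Sigma$ is not a planar surface with elliptic boundary having standard generators of length at most $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If a curve $\gamma$ violates this, Lemma~\ref{l:join} gives $a(\cC\cup\gamma)\le a(\cC)+O(\delta)$. By Proposition~\ref{p:deg}, $\cC\cup\gamma$ is free once $\delta$ is small. This contradicts maximality or our standing assumption. We now decrease $\delta$, so that (1) applies to bounded products of loops of length $\delta$.

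(2) By (1), the two curves are close to the identity. So is their commutator, which is therefore not elliptic. By Lemma~\ref{l:handle} its trace is $2$, so the handle is reducible. This contradicts (1), or the assumption that $\Sigma$ is non-elementary.

(3) For three holes the generators are fixed rotations without a common centre, so this is clear. With more holes, (1) says that the product of any two generators is not elliptic. The centres are close and the angles lie in $\frac{2\pi}N\Z$, so any two angles are opposite. Thus all the generators are half-turns. A curve round three holes is then elliptic, so there are four holes. Four half-turns with trivial product have collinear centres, and $\Sigma$ is elementary.
\end{proof}

\section{Removing folds}\label{s:folds}

Fix a non-elementary piece $\Sigma$. This section proves the following.

\begin{prop}\label{p:piece}
The piece $\Sigma$ carries a positive or negative structure with the given holonomy, in which the elliptic boundary curves are cone points and the parabolic ones are cusps.
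\end{prop}

\subsection{Blocks and configurations}
For $\gamma$ hyperbolic or parabolic, the cylinder $\HH/\langle\gamma\rangle$ is foliated by \emph{level curves}, namely equidistant curves of the axis or horocycles. Their length is a convex function of the signed distance, with logarithmic derivative at most $1$ in absolute value.

A \emph{block} is a connected subsurface of $\Sigma$ with a complete positive or negative structure having finitely many singular points. We require that elliptic boundary curves be cone points, and that each end map isometrically onto an end of its cylinder. The \emph{collar} of an end is the largest embedded open annulus without singular points that contains the end and maps isometrically onto a union of level curves. Its boundary is the \emph{front}.

Suppose a boundary curve of a structure develops to an embedded curve in its cylinder, as a geodesic loop does. We can then \emph{attach an end} by gluing on the half of the cylinder that lies on the other side.

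A \emph{configuration} consists of disjoint hyperbolic or parabolic curves in $\Sigma$, possibly parallel or peripheral, and a block on each complementary component. The parabolic boundary curves of $\Sigma$ must be cusps. In the collar of every other end we mark a level curve, these being disjoint in each block.

Cutting off the ends at the marked curves and joining by level annuli gives a map on $\Sigma$. The \emph{defect} is the maximum of the lengths of the marked curves and of $\area-a(\Sigma)$. A \emph{state} is a configuration in which adjacent blocks have opposite signs and their marked curves coincide. These curves are its \emph{folds}.

Let $\eta>0$ be a small parameter. Constants in $O(\eta)$ do not depend on $\eta$, and $\eta$ is chosen after all of them, so that Lemma~\ref{l:tame} applies. \emph{Short} means of length $O(\eta)$, and \emph{near} means at distance $O(\eta)$.

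A configuration is \emph{small} if it has boundedly many blocks and defect $O(\eta)$. By Gauss--Bonnet it then has boundedly many singular points, and its annular blocks are full cylinders. By Lemma~\ref{l:join}, the area of a block cut along short curves is determined up to $O(\eta)$ by its holonomy. So the operations below, which change signs only on parts of area $O(\eta)$, preserve smallness.

A collar cannot contain a level curve of another end unless the block is an annulus. Hence short level curves in different collars of a non-annular block become disjoint when moved outwards by $O(\eta)$. We make such adjustments without comment. In particular, moving marked curves outwards turns a small configuration with alternating signs into a small state.

A \emph{cigar} is a disc with two cone points whose rotation angles are opposite.

\begin{lem}\label{l:models}
The following blocks exist with either sign, and have area $O(\eta)$ when cut along short level curves.
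\begin{enumerate}
\item A pair of pants with given hyperbolic or parabolic boundary holonomies $\alpha$, $\beta$, $(\alpha\beta)^{-1}$ that move a point $x$ by $O(\eta)$. Its three fronts are near $x$.
\item A cigar whose boundary has translation length $O(\eta)$. Its front and its cone points are near the axis.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Relabel so that $\alpha\beta$ moves $x$ furthest. The broken path $x,\alpha x,\alpha\beta x$ makes angles at most $\pi/2$ with its chord, and one of them is at most $\pi/3$. As $\alpha\beta$ is close to the identity, the periodic extension of this path is monotone in some direction of the conformally flat cylinder. So it is embedded. Take the figure eight formed by the geodesic loops $\alpha,\beta$ at $x$, and attach ends along $\alpha$, $\beta$ and the broken path.

(2) Let $o,o'$ be the centres and $\gamma$ the boundary holonomy, of translation length $\ell$. If the angles are $\pm\theta$, then $\sinh(\ell/4)=|\sin(\theta/2)|\sinh(d(o,o')/2)$, so the centres are near each other. The zigzag $o,o',\gamma o,\dots$ crosses the axis obliquely at the midpoints of its edges, so it is embedded in the cylinder. Attach an end on either side, and glue the two edges together.
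\end{proof}

\begin{lem}\label{l:short}
In a small configuration, no curve of the configuration bounds cigars on both sides. Let $X$ be a block which is not a cigar.
\begin{enumerate}
\item Every short curve in $X$ near a short level curve is hyperbolic or parabolic. In particular, no cone point is near such a level curve.
\item Perpendiculars from an end that meet on a short front arrive with developed directions differing by $O(\eta)$. Hence a short front contains a branch point.
\end{enumerate}
\end{lem}

\begin{proof}
Two cigars could be replaced by those of Lemma~\ref{l:models}(2), contradicting Lemma~\ref{l:tame}(3).

(1) By Lemma~\ref{l:tame}(1), any other short curve surrounds a single cone point. Its band sum with the level curve is short and elliptic, so it surrounds a single cone point too. The two angles are nearly opposite, hence opposite, and $X$ is a cigar.

(2) The two perpendiculars and an arc of a level curve form a short simple loop. By (1) its holonomy is close to the identity. So the front cannot touch itself at a regular point, where the directions would be opposite. By maximality of the collar, it must contain a singular point.
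\end{proof}

\subsection{Moving branch points}
We recall the surgery of \cite{Tan,CDF}. Let $p$ be a branch point of order $k$. A segment of length $s$ starting from its developed image has $k+1$ lifts at $p$. Suppose they lie in an embedded ball about $p$ and have no singular points in their interiors. Slit along them, and glue each side to the facing side of the next slit.

This moves $p$ to the endpoints, and merges it with any singular points there. The holonomy is unchanged, and so is the structure off the slits. Distances to $p$ change by at most $s$, and collars shrink by at most $s$. A \emph{motion} is a succession of such moves, and its length is the sum of their lengths.

\begin{lem}\label{l:motion}
Work near a short level curve in a block of a small configuration, other than a cigar.
\begin{enumerate}
\item An infinite motion of a branch point $p$ of length $O(\eta)$ converges, and the injectivity radius at $p$ stays bounded below.
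\item If two branch points are at distance $d=O(\eta)$, a motion of length at most $d$ lowers the number of singular points.
\item If the front is short, the collar can be lengthened by any prescribed amount $O(\eta)$, by motions of total length $O(\eta)$ near the front.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $t_n$ be the length remaining after step $n$. The balls of radius $2t_n$ about $p$ at step $n$ are nested, and each contains all later slits. If one of them lies in a disc, the rest of the motion takes place in that disc and the claim follows.

Otherwise, fill in their complementary discs to obtain nested essential subsurfaces $K_n$. These are eventually all isotopic, and their boundary lengths are $O(t_n)$. Fix a large $n$ and a boundary curve of $K_n$. For $m>n$, a path from this curve to $p$ of length at most $3t_n$ crosses an annulus to the parallel boundary curve of $K_m$. So the holonomy of this curve has arbitrarily small displacement on a bounded subset of $\HH$, and it fixes a point. This contradicts Lemma~\ref{l:short}(1).

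(2) Move one point along a shortest path to the other, in steps of half the injectivity radius, stopping at any singular point met by a slit. Each step lowers the distance by its length. By (1), the process ends.

(3) If the front contains two branch points, apply (2). This costs $O(\eta)$ and happens boundedly often. If it contains only one, move that point in the direction continuing a perpendicular from the end. By Lemma~\ref{l:short}(2) and the first variation formula, a sufficiently small move of length $s$ lengthens the collar by at least $s/2$. By (1), the process continues past any accumulation time, until the prescribed gain is reached.
\end{proof}

Suppose that the blocks on the two sides of a curve have the same sign. Their collars are then half-cylinders pointing in opposite directions. The \emph{gap} is the distance between them.

\begin{lem}\label{l:close}
In a small configuration, a curve with equal signs on its two sides and gap $O(\eta)$ can be removed, giving a small configuration. The other collars shrink by $O(\eta)$.
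\end{lem}

\begin{proof}
If the collars overlap, glue along a common short level curve. The two copies of this curve are not near each other within a block, since that would give a short dual curve, contrary to Lemma~\ref{l:tame}(2).

If they do not overlap, both fronts are short by convexity of the length. For the same reason as before, they are not near each other within a block. One side is not a cigar. Lengthen its collar by Lemma~\ref{l:motion}(3). This does not affect the other collar, so the two now overlap.
\end{proof}

\subsection{Merging two folds}

\begin{lem}\label{l:cut}
Let $X$ be a non-annular block of a small configuration, in which two marked curves are near each other.
\begin{enumerate}
\item If $X$ is a pair of pants, it has area $O(\eta)$, and its three fronts are short and near one another.
\item Otherwise $X$ can be replaced by blocks of the same sign, cut along one further curve which is non-peripheral in $X$. This curve has gap $O(\eta)$ and marked curves near the given ones. The other collars shrink by $O(\eta)$.
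\end{enumerate}
\end{lem}

\begin{proof}
(1) The band sum of the two marked curves is short, so by Lemma~\ref{l:short}(1) the third boundary is an end. Comparison with Lemma~\ref{l:models}(1) gives area $O(\eta)$. Hence the fronts are short, and by Gauss--Bonnet there is exactly one branch point. All three fronts pass through it.

(2) Neither collar contains the other marked curve, so there is a branch point $v$ near both. The two ends are represented by disjoint simple loops at $v$ of length at most some $L=O(\eta)$. Apply Lemma~\ref{l:motion}(2) boundedly many times, enlarging $L$ as necessary. We can then assume that no other singular point lies within $KL$ of $v$, where $K$ is a large constant depending only on the genus.

Tighten the two loops. There are no cone points nearby, so the metric is locally CAT$(-1)$. We obtain concatenations of simple geodesic loops at $v$, disjoint away from $v$. These form a family $\mathcal L$, which has at least two members because $X$ is not an annulus.

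Enlarge $\mathcal L$ as long as there is a further simple geodesic loop at $v$, disjoint from its members and at most $100$ times longer than the longest. This stops after boundedly many steps. Let $\ell=O(\eta)$ be the greatest length in $\mathcal L$. If some member is non-peripheral, cut along it and attach an end on each side.

Otherwise each member bounds an end. Remove these ends and cut open at $v$. The remaining surface $X_0$ has a boundary component running through all the members of $\mathcal L$.

Every corner of this boundary has angle at least $\pi$. Indeed, a smaller corner would contain a new loop of length at most $2\ell$, or span a triangle with all its sides in $\mathcal L$. In the second case $X$ would be a pair of pants. Moreover, this boundary has an embedded neighbourhood of width $10\ell$, since a shortest orthogonal arc returning to it would give a new loop.

Take two consecutive sides $\alpha,\beta$, developing to the path $x,\alpha x,\alpha\beta x$. Let $\Delta$ be the triangle with these vertices.
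\begin{itemize}
\item If $\Delta$ lies on the outer side of the path, glue it to $X_0$ along $\alpha$ and $\beta$.
\item If $\Delta$ is degenerate, glue together any overlapping parts of $\alpha$ and $\beta$.
\item If $\Delta$ lies on the inner side, the corner between $\alpha$ and $\beta$ is congruent modulo $2\pi$ to an angle of $\Delta$. It therefore exceeds $2\pi$, and a copy of $\Delta$ along $\alpha$ embeds in the neighbourhood above. Remove this copy, and glue its side $[\alpha x,\alpha\beta x]$ to $\beta$.
\end{itemize}
In each case $\alpha$ and $\beta$ are replaced by one geodesic loop with holonomy $\alpha\beta$. This loop is non-peripheral, as $X$ is not a pair of pants. Attach an end along it, restore the other ends, and use Lemma~\ref{l:models}(1) at $x$ for the pants $(\alpha,\beta,\alpha\beta)$.
\end{proof}

\begin{lem}\label{l:merge}
If two distinct folds of a small state are near each other in a block $X$, there is a small state with fewer folds.
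\end{lem}

\begin{proof}
Call the folds $c_1,c_2$. If $X$ is an annulus, delete it and apply Lemma~\ref{l:close} to its two neighbours.

Otherwise take a short path from $c_1$ to $c_2$. Whenever it crosses a block that is not a pair of pants, between two distinct ends, apply Lemma~\ref{l:cut}(2). Then choose a new short path. Each step adds a new curve, so after boundedly many steps the path crosses only pairs of pants. By Lemma~\ref{l:cut}(1), we may assume that it crosses each of them once.

Glue these pants along the curves crossed, to form a planar surface $Q$. By Lemma~\ref{l:cut}(1), $Q$ has area $O(\eta)$, its fronts are all near one point $x$, and its standard generators are short.

Choose a new pants decomposition of $Q$ by words of bounded length, with one pair of pants $Y$ containing both $c_1$ and $c_2$. The new curves are hyperbolic or parabolic by Lemma~\ref{l:tame}(1). Apply Lemma~\ref{l:models}(1) at $x$, giving $Y$ the sign opposite to that of $X$, and the other pants the sign of $X$. If the third boundary curve of $Y$ was an end of $X$, keep beyond it an annular block with the sign of $X$.

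The curves $c_1$ and $c_2$ now have equal signs on their two sides and gap $O(\eta)$. So does every curve introduced in $X$, except the third boundary curve of $Y$. Remove all these by Lemma~\ref{l:close}. The two folds $c_1,c_2$ have been replaced by one.
\end{proof}

\subsection{Existence of states}

\begin{lem}\label{l:exist}
There are states with boundedly many folds and arbitrarily small defect.
\end{lem}

\begin{proof}
Apply Proposition~\ref{p:deg} to $\cC$, and consider the surfaces $Y\subset\Sigma$ for large $n$. By Lemma~\ref{l:tame}(1), their boundary curves are hyperbolic or parabolic, except for the elliptic boundary curves of $\Sigma$.

Suppose $u_Y$ is not constant. Cut off its cusps along geodesic loops of small length. Triangulate geodesically, with the singular points and the remaining punctures among the vertices. The triangulation persists for the holonomy at step $n$, the cone points being placed at the new centres.

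There is one modification. Consider a puncture developing to $x$, whose holonomy $\gamma_n$ tends to the identity. Going once round it, an edge $[x,y]$ returns as $[x,\gamma_ny]$, and we must add the triangle $(x,\gamma_ny,\gamma_nx)$. Along a subsequence, the direction from $x$ to $\gamma_nx$ converges. Choose the triangulation with $[x,y]$ perpendicular to this direction, on the side that gives the added triangle the sign of $u_Y$. All the boundary curves other than the cone points are now geodesic loops of small length. Attach ends to them.

Suppose $u_Y$ is constant. Every fixed loop of $Y$ then has length tending to $0$, so $Y$ is planar by Lemma~\ref{l:tame}(2). If it has no cone point, cut it into pants and use Lemma~\ref{l:models}(1). If it has one, then by Lemma~\ref{l:tame}(3) it also has a non-elliptic boundary curve. It is then a cigar, as in the proof of Lemma~\ref{l:short}(1), and we use Lemma~\ref{l:models}(2).

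Insert an annular block of the opposite sign between adjacent blocks of equal sign. Do the same at any parabolic boundary curve of $\Sigma$ which is not yet a cusp. Moving the marked curves outwards gives the required states.
\end{proof}

\subsection{Proof of Proposition~\ref{p:piece}}
Let $k$ be the least integer for which there are states with $k$ folds and arbitrarily small defect. Choose $\eta$ so small that none of the small states produced above can have fewer than $k$ folds. Take a state with $k$ folds and defect at most $\eta/2$. We assume $k>0$ and derive a contradiction.

\emph{Step 1: every fold is parabolic and can be shrunk indefinitely.}
The two blocks at a fold lie on the same side of it in its cylinder. To \emph{advance} the fold is to move it towards that side, within both collars. This lowers the area by twice the area swept.

A fold of length at most $\eta$ can always be advanced by $\eta$. Indeed, by Lemma~\ref{l:merge} no other fold is near it. On a side that is not a cigar, Lemma~\ref{l:motion}(3) lengthens the collar as far as necessary. This disturbs neither the other folds nor, by Stokes' theorem, the area.

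On a side that is a cigar, use the block of Lemma~\ref{l:models}(2). Its collar is long enough unless the fold is near the axis or has passed it. In that case the cigar of the opposite sign would have gap $O(\eta)$ with the neighbouring block. Lemma~\ref{l:close} would then remove the fold, which is impossible.

Advance the fold repeatedly. If its length ever reached $\eta$, the area swept would be at least $\eta/2$. The total area would then be less than $a(\Sigma)$, which is absurd. So the fold is parabolic and advances towards its fixed point.

It follows that, for each block $X$, the number $a(X)$ is the absolute value of the limiting signed area. It also follows that the only annular blocks are cusps of $\Sigma$.

\emph{Step 2: loops adjacent to a fold.}
Let $c$ be a fold, normalised to act by $z\mapsto z\pm1$. Let $X$ be a block on one side, and let $\widehat X$ be $X$ together with the reducible handles at its cusps. We claim that $\widehat X$ contains, adjacent to $c$, either
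\begin{itemize}
\item[(H)] a hyperbolic loop fixing $\infty$; or
\item[(D)] a sequence of loops $\beta$ with bounded traces and $0\ne\beta_{21}\to0$.
\end{itemize}
If $X$ is an annulus, its handle gives (H). Otherwise apply Proposition~\ref{p:deg} to the union of $\cC$ and the folds. The areas of the $u_Y$ with $Y\subset X$ add up to $a(X)$, and their signed areas add up to the limiting signed area of $X$. So every non-constant $u_Y$ has the sign of $X$.

For large $n$, start from an annulus along $c$. Add surfaces $Y\subset X$ and glue along curves of $\cC_n$ for as long as the holonomy consists of translations. Call the resulting subsurface $W$. The translations along its oriented boundary curves add up to zero. So some boundary curve $c'$ has a translation of sign opposite to that of $c$, and of size bounded below in terms of the genus.

All folds of $X$ are of the type found in Step 1, so $c'$ is not a fold of $X$. If $c'$ is a cusp of $X$, its handle gives (H). If $c'$ is glued to another boundary curve of $W$, a loop crossing $c'$ fixes $\infty$. By maximality of $W$ it is not a translation, and we again have (H).

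In the remaining case, $c'$ bounds a further surface $Y$. As a boundary curve of $Y$, it lies in the same parabolic conjugacy class as $c$. This is the class opposite to that of a cusp with the sign of $X$. So its holonomy in the normalisation of $Y$ tends to the identity. Therefore the base point of $Y$ develops to a height $y_n\to\infty$.

Fixed simple generators $\beta$ of $\pi_1(Y)$ have bounded displacement at this point. They have bounded traces and $\beta_{21}=O(1/y_n)$, and by maximality they are not all translations. Joining them to $c$ through $W$ gives (H) or (D).

\emph{Step 3: if $\widehat X$ is not reducible, (D) holds.}
Let $\alpha$ be as in (H). Some simple loop $\beta$ adjacent to $c$, and disjoint from $\alpha$ away from the base point, does not fix $\infty$. Pushing the boundary $c$ round $\alpha$ a total of $m$ times turns $\beta$ into $\alpha_1^m\beta\alpha_2^{-m}$. Here $\alpha_1,\alpha_2$ fix $\infty$ and have the same multiplier $\lambda$, which we may take greater than $1$. The lower left entry of this loop is $\lambda^{-m}\beta_{21}$. Its trace is bounded, because $\alpha_2^{-m}\alpha_1^m$ is a bounded translation. This gives (D).

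Since $\Sigma$ is not reducible and all the folds are parabolic, some $\widehat X$ is not reducible. At one of its folds we have (D) on one side, and (H) or (D) on the other. This contradicts Lemma~\ref{l:para}. Hence $k=0$, and $\Sigma$ is a single block. \qed

\section{Completion of the proof}\label{s:end}

\subsection{Reassembling the pieces}

\begin{prop}\label{p:closed}
Let $\rho$ be a rational non-elementary representation of a closed surface, with no free trivial curve. Then one of the following holds.
\begin{enumerate}
\item $\rho$ is the holonomy of a positive or negative structure.
\item There are automorphisms $\phi_n$, induced by mapping classes, such that $\rho\circ\phi_n$ converges to a non-trivial representation with finite image.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\cC$ as in \S\ref{ss:free}, and give each non-elementary piece the structure of Proposition~\ref{p:piece}.

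We first extend these structures over the reducible handles. Let $T$ be such a handle, with boundary $c$ fixing $\infty$. Its group of multipliers is non-trivial. If it were dense, $T$ would contain curves with multipliers tending to $1$ and different from $1$. Together with a fixed loop outside $T$ not fixing $\infty$, these would contradict Lemma~\ref{l:para}(1). So the group is generated by some $\lambda>1$.

Cut off the cusp at $c$ along a horocycle, and write its length as $(\lambda-1)\tau$. Take a horocyclic annulus with boundary lengths $\lambda\tau$ and $\tau$. Glue the cut horocycle and the shorter boundary, side by side, to the longer boundary. This gives a handle with one branch point, boundary holonomy $c$ and multiplier group $\lambda^\Z$.

In a symplectic basis with multipliers $(1,\lambda)$, the commutator determines the first generator. So these data determine the holonomy of the handle up to conjugation by a translation. Twisting the gluing along $c$ gives $\rho|_T$.

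Next consider a four-holed sphere as in Lemma~\ref{l:elem}. Its mapping classes act on the two differences between consecutive centres through a finite-index subgroup of $\mathrm{SL}(2,\Z)$, up to sign. These differences are rationally independent, so they can be made to tend to zero. Do this in every such piece. Along a subsequence we obtain a limit $\rho'$ in which the four centres of each such piece coincide. The holonomies of the other pieces are unchanged up to conjugacy, and $\rho'$ is rational.

Let $Q$ be a component of the union of the elliptic curves of $\cC$ and the elementary pieces other than handles. Then $\rho'|_Q$ fixes a point, and has finite non-trivial image. If $Q$ is the whole surface, we are in case (2).

Otherwise, map each $Q$ to its fixed point. We get a map for $\rho'$ of area at most $a(\cC)=a(\rho)$. Since $a(\rho)\le a(\rho')$ by semicontinuity, Lemma~\ref{l:fuse}(2) shows that the structures adjacent to each $Q$ have the same sign. By connectedness all the structures have the same sign, say positive.

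Each $Q$ has at least two boundary curves, because its holonomy is abelian and its boundary is elliptic. Each handle of $Q$ contains a trivial non-separating curve. Remove these handles, apply Lemma~\ref{l:fuse}(1), and restore them by Lemma~\ref{l:sum}(2). This realises $\rho'$, and hence $\rho$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Suppose that $\rho$ is geometrisable and discrete, with $\vol(\rho)=\vol(G\backslash\HH)$. The developing map descends to a branched covering $S\to G\backslash\HH$ of degree one. So there are neither branch points nor orbifold points, and $\rho$ is faithful. This is the known half of the statement \cite{Tan,Fa26}.

For the converse, let $\vol(\rho)>0$. By Theorem~\ref{B} we may assume that $\rho$ is rational. Choose a maximal free multicurve of trivial curves, cut along it and cap off with discs. Discarding spheres, we obtain a decomposition
\[
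S=S_1\#\cdots\#S_m\#T_1\#\cdots\#T_r .
\]
Here $\rho$ induces rational representations $\rho_i$ on the closed surfaces $S_i$, and sends the generators of each torus $T_j$ to $1$ and some $\beta_j$. By Lemma~\ref{l:join} we have $a(\rho)=\sum a(\rho_i)$. By maximality, no $S_i$ has a free trivial curve.

Some $\rho_i$, say $\rho_1$, has positive volume. By Proposition~\ref{p:closed}, $S_1$ carries a positive structure. Let $G_1$ be its holonomy group. No $S_i$ carries a negative structure, since Lemma~\ref{l:sum}(1) would give $a(\rho)<\sum a(\rho_i)$.

Suppose that $\rho_i$ is elementary. Then every trivial curve of $S_i$ is free: map $S_i$ to the fixed point, into the invariant geodesic, or towards the fixed point at infinity, keeping the curve constant. So $S_i$ has no trivial curve.

We claim that $S_i$ is then a torus. In higher genus, a representation fixing a point of $\HH$ or preserving a geodesic has an abelian handle, whose boundary is trivial. In the reducible case, a handle has a parabolic boundary $c$ and contains a hyperbolic loop fixing the same point $\infty$. On the other side of $c$, moving the foot of the connecting tube gives adjacent loops whose holonomies are arbitrary $G_1$-conjugates of the generators of $S_1$. As $G_1$ acts cocompactly, we can choose these with bounded displacement at heights tending to infinity. They do not all fix $\infty$, and this contradicts Lemma~\ref{l:para}(1).

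So $S_i$ is a torus with no trivial curve. Being rational, $\rho_i$ has dense image in a hyperbolic or parabolic one-parameter group. The $\mathrm{SL}(2,\Z)$-orbit of a vector with rationally independent entries is dense in $\R^2$. Passing to the orbit closure, we may therefore replace $\rho_i$ by $(1,\beta)$ with $\beta\notin G_1$.

Similarly, if $\rho_i$ is as in Proposition~\ref{p:closed}(2), we replace it by its limit with finite image. Then $S_i$ becomes a connected sum of tori with holonomies $(1,\beta)$, and some $\beta$ is non-trivial of finite order.

We now have a connected sum of surfaces with positive structures and of tori with holonomies $(1,\beta)$. By Lemma~\ref{l:sum}, it is geometrisable as soon as there are two positive summands, or a branch point, or some $\beta\notin G_1$. Indeed, each application of that lemma leaves a branch point for the next.

In the remaining case, $S_1$ is the only positive summand and is unbranched, and every $\beta$ lies in the torsion-free group $G_1$. In particular no limit was taken. So $G=G_1$ is discrete and $\vol(\rho)=\vol(G\backslash\HH)$. If $r=0$, then $\rho$ is the holonomy of $S_1$. If $r>0$, then $\rho$ is non-faithful, and it is one of the stated exceptions. \qed

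\end{document}
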